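\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\Pri}{{\mathcal P}}
\newcommand{\cc}{{\mathbf c}}
\newcommand{\D}{{\mathbf D}}
\newcommand{\Nm}{{\mathrm N}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\im}{\operatorname{im}}

\newenvironment{Proof}{\par\noindent{\sc Proof:}}%
                      {\hspace*{\fill}\nobreak$\square$\par\medskip}
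\newenvironment{ProofOf}[1]{\par\noindent{\sc Proof of #1:}}%
                      {\hspace*{\fill}\nobreak$\square$\par\medskip}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Remark}[Proposition]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title[Large Tate-Shafarevich groups]
{Large Tate-Shafarevich groups with a prescribed mod $3$ representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $3$-torsion of the Tate-Shafarevich group is unbounded
among elliptic curves over $\Q$ with surjective mod $3$ Galois
representation. The earlier constructions over $\Q$ of large $p$-Selmer
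groups, for $p$ odd, depend on a rational $p$-isogeny. More generally, given
any elliptic curve $E$ over a number field, we find curves $3$-congruent to
$E$ with bounded rank, conductor $\exp(O(k^2))$, and Tate-Shafarevich group
containing $(\Z/3\Z)^k$. For the curves $5$-congruent to $E$ we prove the same
lower bound for the $5$-Selmer group.
\end{abstract}

\maketitle

\section{Introduction}

Cassels \cite{Cassels} proved that $\Sha(E/\Q)[3]$ is unbounded as $E$ runs
over the elliptic curves over $\Q$. Through the work of B\"olling
\cite{Bolling}, Kramer \cite{Kramer}, Fisher \cite{F57} and Matsuno
\cite{Mat07}, the same is known for $\Sha(E/\Q)[p]$ when $p=2,3,5,7,13$. For
odd $p$ these constructions all use a rational $p$-isogeny; see \cite{BC} for
a recent account. Kloosterman \cite{Kl} drew attention to the fact that $E[p]$
is reducible in the known examples, and raised the problem of constructing
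large $p$-Selmer groups when it is irreducible. Such groups should exist by the
heuristics in \cite{Delaunay}, \cite{PR}. As far as we know it has remained
open, for every odd $p$, whether even the $p$-Selmer group is unbounded among
elliptic curves over $\Q$ without a $p$-isogeny.

In this paper we solve the problem for Selmer groups when $p=3,5$, and for
Tate-Shafarevich groups when $p=3$. We work over an arbitrary number field,
and the Galois module $E[p]$ may be that of any elliptic curve given in
advance. The groups we construct have dimension at least a constant times
$\sqrt{\log N}$, where $N$ is the conductor. This is the maximal order
suggested by the heuristics. We are not able to separate the Tate-Shafarevich
group from the Mordell-Weil group when $p=5$.

The case $p=2$ is different, since quadratic twists preserve $E[2]$. It is
treated by Mazur and Rubin \cite{MR}, and in full generality by Kim and Yu
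\cite{KY}. For arbitrary $p$, large Tate-Shafarevich groups have been
constructed over varying number fields \cite{Kl}, over a fixed cyclic
extension of $\Q$ of degree $p$ \cite{Mat09}, and for abelian varieties of
higher dimension \cite{FS}. These methods do not apply to elliptic curves
over $\Q$.

Our results are stated in Section~\ref{sec:back}. In Section~\ref{sec:fam} we
recall the families of $p$-congruent curves of Rubin and Silverberg \cite{RS},
in the form given by Fisher \cite{FH}. When $p=3$ we pass from a plane cubic
to its Hessian. This leaves the $3$-torsion of the Jacobian unchanged, and
supplies a rational point of order $2$.

In Sections~\ref{sec:primes} and~\ref{sec:selmer} we construct many classes in
$H^1(K,E[p])$, each ramified at one auxiliary prime. Most of their span lies
in the Selmer group of any $p$-congruent curve with multiplicative reduction
at these primes and few other bad primes. The idea of enlarging a Selmer group
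by changing local conditions at well chosen primes is taken from work on
twisting \cite{MR} and on level raising \cite{GP}, \cite{LL}. The closest
result is that of Le Hung and Li \cite{LL}, who obtain arbitrary $2$-Selmer
ranks for modular abelian varieties with a fixed mod $2$ representation. To
stay among elliptic curves we have to accept further bad primes that we cannot
choose. In Section~\ref{sec:param} we bound their number by a sieve, as was
done for curves with an isogeny in \cite{KS}, \cite{Kl}.

In Section~\ref{sec:rank} we bound the rank by descent via $2$-isogeny.
Playing one descent against another is a standard way of exhibiting elements
of $\Sha$; see for example \cite{Kl}, \cite{Mat07}. In Section~\ref{sec:large}
we show that the auxiliary primes exist and may be taken small.
Section~\ref{sec:example} gives an explicit family over $\Q$ to which the
results apply.

\section{Background and overview}
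\label{sec:back}

Let $K$ be a number field with ring of integers $\OO_K$ and absolute Galois
group $G_K$. The absolute norm of an ideal $\fa$ is $\Nm\fa$, and the absolute
norm of the conductor of an elliptic curve $E/K$ is $N(E)$. For a prime $p$
there is an exact sequence of $\F_p$-vector spaces
\begin{equation}
\label{kummer}
0 \to E(K)/pE(K) \to \Sel_p(E/K) \to \Sha(E/K)[p] \to 0 .
\end{equation}
Here $\Sel_p(E/K)$ consists of the $\xi \in H^1(K,E[p])$ with
$\loc_v \xi \in \LL_v(E)$ for all places $v$, where $\LL_v(E)$ is the image of
$E(K_v)$ in $H^1(K_v,E[p])$.

Suppose that $p$ is odd and put $M=E[p]$. The cup product and the Weil pairing
define a non-degenerate symmetric form $\langle~,~\rangle_v$ on $H^1(K_v,M)$.
We call a subspace {\em Lagrangian} if it is its own orthogonal complement. We
use local and global duality in the following form; see
\cite[Chapter I]{Milne} or \cite[Section 4]{PR}.

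\begin{Theorem}[Tate, Poitou]
\label{duality}
\begin{enumerate}
\item Each $\LL_v(E)$ is Lagrangian. If $v \nmid p$ is a prime of good
reduction then $\LL_v(E)$ is the space of unramified classes, and has
dimension at most $2$.
\item Let $T$ be a finite set of places containing the infinite places, the
primes above $p$ and the bad primes of $E$. Then the classes in $H^1(K,M)$
unramified outside $T$ have Lagrangian image in
$\bigoplus_{v \in T} H^1(K_v,M)$.
\end{enumerate}
\end{Theorem}

In particular $\sum_v \langle \loc_v \xi, \loc_v \xi' \rangle_v = 0$ for all
$\xi,\xi' \in H^1(K,M)$.

\begin{Definition}
An elliptic curve $E'/K$ is {\em $p$-congruent} to $E$ if there is a
$G_K$-equivariant isomorphism $E'[p] \cong E[p]$ compatible with the Weil
pairings.
\end{Definition}

Our main result is the following.

\begin{Theorem}
\label{mainthm}
Let $E$ be an elliptic curve over a number field $K$, and let $p=3$ or $5$.
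There is a constant $C$, depending only on $E$ and $K$, such that for every
integer $k \ge 1$ there is an elliptic curve $E'/K$, $p$-congruent to $E$,
with the following properties.
\begin{enumerate}
\item $\log N(E') \le C k^2$.
\item $\dim \Sel_p(E'/K) \ge k$.
\item If $p=3$ then $\rank E'(K) \le C$ and $\dim \Sha(E'/K)[3] \ge k$.
\end{enumerate}
\end{Theorem}

No hypothesis is made on the image of Galois, and we do not assume that $\Sha$
is finite.

\begin{Corollary}
\label{corQ}
There is a constant $c>0$ such that
\begin{enumerate}
\item infinitely many elliptic curves $E/\Q$ with surjective mod $3$
representation satisfy $\dim \Sha(E/\Q)[3] \ge c \sqrt{\log N(E)}$,
\item infinitely many elliptic curves $E/\Q$ with surjective mod $5$
representation satisfy $\dim \Sel_5(E/\Q) \ge c \sqrt{\log N(E)}$.
\end{enumerate}
\end{Corollary}
\begin{Proof}
We apply Theorem~\ref{mainthm} to $y^2+y=x^3-x$, whose mod $p$ representation
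is surjective for every $p$ by \cite[Section 5.5]{Serre}.
\end{Proof}

\begin{Corollary}
Let $E/K$ be an elliptic curve and $p$ a prime. The $p$-Selmer groups of the
curves $p$-congruent to $E$ are unbounded if and only if $p \le 5$.
\end{Corollary}
\begin{Proof}
For $p=2$ the quadratic twists of $E$ suffice, by \cite[Theorem 2]{KY}. For
$p=3,5$ we use Theorem~\ref{mainthm}. For $p \ge 7$ the curves in question come
from $K$-rational points on a twist of $X(p)$. This curve has genus at least
$3$, so by Faltings' theorem they are finite in number.
\end{Proof}

\begin{Remark}
In the model of Poonen and Rains \cite{PR} the probability that $\Sel_p$ has
dimension $k$ is of order $p^{-k(k-1)/2}$. One therefore expects that, in the
absence of a $p$-isogeny, the exponent $2$ in Theorem~\ref{mainthm}(i) cannot
be lowered. We do not prove any such upper bound for the Selmer group.
\end{Remark}

From now on $E/K$ and $p \in \{3,5\}$ are fixed, and $M=E[p]$. Constants,
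including implied constants, depend only on $E$ and $K$ unless we say
otherwise.

\section{The families of congruent curves}
\label{sec:fam}

We write $E$ in the form $y^2=x^3-27c_4x-54c_6$ and put
$\delta=c_4^3-c_6^2 \ne 0$. The {\em Hesse polynomials} $\D$, $\cc_4$, $\cc_6$
of \cite[Section 8]{FH} are binary forms in $\lambda,\mu$ whose coefficients
are universal polynomials in $c_4,c_6$. Their degrees are $4,4,6$ if $p=3$ and
$12,20,30$ if $p=5$.

\begin{Theorem}[Rubin, Silverberg, Fisher]
\label{hesse}
\begin{enumerate}
\item We have $\cc_4^3-\cc_6^2=\delta\, \D^p$, and the form $\D\,\cc_4$ has
distinct roots in $\PP^1$.
\item If $\lambda,\mu \in K$ and $\D(\lambda,\mu) \ne 0$ then
\[ y^2 = x^3 - 27 \cc_4(\lambda,\mu) x - 54 \cc_6(\lambda,\mu) \]
is an elliptic curve $p$-congruent to $E$.
\end{enumerate}
\end{Theorem}
\begin{Proof}
The identity is \cite[(8.1)]{FH}. By \cite[Lemma 8.4]{FH} the roots of $\D$
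and $\cc_4$ are, after a linear change of variables, the vertices and the
centres of the faces of a regular tetrahedron or icosahedron. Part (ii) is
contained in \cite[Theorem 13.2]{FH}; see also \cite{RS}.
\end{Proof}

For $p=3$ the formulae are
\begin{align*}
\D &= \lambda^4 - 6c_4\lambda^2\mu^2 - 8c_6\lambda\mu^3 - 3c_4^2\mu^4, \\
\cc_4 &= c_4\lambda^4 + 4c_6\lambda^3\mu + 6c_4^2\lambda^2\mu^2
 + 4c_4c_6\lambda\mu^3 + (4c_6^2-3c_4^3)\mu^4, \\
\cc_6 &= c_6\lambda^6 + 6c_4^2\lambda^5\mu + 15c_4c_6\lambda^4\mu^2
 + 20c_6^2\lambda^3\mu^3 + 15c_4^2c_6\lambda^2\mu^4 \\
 & \qquad + 6(3c_4^4-2c_4c_6^2)\lambda\mu^5 + (9c_4^3c_6-8c_6^3)\mu^6 .
\end{align*}
The member with $(\lambda,\mu)=(0,1)$ is the Jacobian of the Hessian of the
plane cubic $E$. It is classical that the Hessian carries a fixed point free
involution (see \cite{AD}). The next lemma makes the corresponding point of
order $2$ explicit.

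\begin{Lemma}
\label{hessian}
If $c_4 \ne 0$ then $y^2=x(x^2+2c_6x+c_4^3)$ is $3$-congruent to $E$.
\end{Lemma}
\begin{Proof}
Since $\D(0,1)=-3c_4^2 \ne 0$, Theorem~\ref{hesse}(ii) shows that $E$ is
$3$-congruent to
\[ y^2 = x^3 - 27(4c_6^2-3c_4^3)x - 54(9c_4^3c_6-8c_6^3). \]
We now replace $(x,y)$ by $(9x+6c_6,27y)$.
\end{Proof}

We abbreviate $\D(t,1)$ to $\D(t)$, and likewise for $\cc_4$ and $\cc_6$.

\begin{Definition}
\label{defEt}
If $p=3$ we put $g_1(t)=\D(t)$, $g_2(t)=\cc_4(t)$ and
\[ E_t : \quad y^2 = x\big(x^2+2\cc_6(t)x+\cc_4(t)^3\big). \]
If $p=5$ we put $g_1(t)=g_2(t)=\D(t)$ and
\[ E_t : \quad y^2 = x^3-27\cc_4(t)x-54\cc_6(t). \]
In both cases $g=g_1g_2$ and $d=[K:\Q]\deg g$.
\end{Definition}

The polynomials $g_1$ and $g_2$ are non-constant by Theorem~\ref{hesse}(i).
Let $F$ be the compositum of $K(M)$, the splitting field of $g$, and the ray
class field of $K$ whose modulus is the product of $8\OO_K$ and the real
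places. Then $F/K$ is Galois and $\mu_p \subset F$.

We fix a positive integer $m_0$, and let $S$ consist of the infinite places of
$K$ and the primes dividing $m_0$. By taking $m_0$ sufficiently divisible we
arrange that
\begin{itemize}
\item every rational prime $\ell \le 2d$ divides $m_0$ (so $30$ divides $m_0$),
\item outside $S$ the curve $E$ has good reduction and $F/K$ is unramified,
\item the ring of $S$-integers of $K$ is a principal ideal domain,
\item $\D$, $\cc_4$ and $\cc_6$ have $S$-integral coefficients,
\item $\delta$, the leading coefficients of $g_1$ and $g_2$, and the resultant
of $\D(t)$ and $\cc_4(t)$ are $S$-units.
\end{itemize}

\begin{Lemma}
\label{reduction}
Let $t \in \OO_K$ with $g(t) \ne 0$. Then $E_t$ is an elliptic curve
$p$-congruent to $E$. At a prime $v \notin S$ it has multiplicative reduction
if $v$ divides $g(t)$, and good reduction otherwise.
\end{Lemma}
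\begin{Proof}
For $p=5$ the first statement is Theorem~\ref{hesse}(ii). For $p=3$ we apply
Lemma~\ref{hessian} to the curve in Theorem~\ref{hesse}(ii).

The Weierstrass equation for $E_t$ is integral at $v$. Its discriminant and
$c_4$-invariant are
\[ \begin{array}{l@{\qquad}l@{\qquad}l}
p=3 & -2^6\, \delta\, \cc_4(t)^6\, \D(t)^3,
    & 2^4\big(4\cc_6(t)^2-3\cc_4(t)^3\big), \\[2pt]
p=5 & 2^6 3^9\, \delta\, \D(t)^5, & 6^4\, \cc_4(t).
\end{array} \]
So $v$ divides the discriminant if and only if it divides $g(t)$. It cannot
divide both $\D(t)$ and $\cc_4(t)$. Together with the identity in
Theorem~\ref{hesse}(i), this shows that the $c_4$-invariant is a unit at $v$
whenever $v$ divides $g(t)$.
\end{Proof}

\section{The auxiliary primes}
\label{sec:primes}

Let $L$ be the largest abelian extension of $F$ of exponent dividing $p$ that
is unramified outside the places above $S$. For a prime $q \notin S$ of $K$ we
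define $L_q$ in the same way, with $S \cup \{q\}$ in place of $S$. These are
finite Galois extensions of $K$, and $L \subset L_q$.

\begin{Lemma}
\label{Lq}
The group $\Gal(L_q/L)$ is generated by the inertia groups above $q$, and has
order at most $p^{[F:K]}$.
\end{Lemma}
\begin{Proof}
The field $L$ is the largest subextension of $L_q/F$ unramified above $q$.
There are at most $[F:K]$ primes of $F$ above $q$, and since $q \nmid p$ each
has cyclic inertia group, of order $1$ or $p$.
\end{Proof}

Let $\Pri$ be the set of primes $q \notin S$ of $K$ that split completely in
$L$. Since $F$ contains the ray class field above, each $q \in \Pri$ has a
totally positive generator $\pi_q \equiv 1 \pmod 8$. We fix one. For distinct
$q,q' \in \Pri$ we write $(q/q')=\pm 1$ for the quadratic residue symbol of
$\pi_q$ modulo $q'$. As $\pi_q$ is a square at the infinite places and at the
primes above $2$, the product formula for the Hilbert symbol gives
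\begin{equation}
\label{recip}
(q/q') = (q'/q).
\end{equation}

\begin{Definition}
\label{admissible}
A sequence $q_1,\ldots,q_{2k}$ of distinct primes in $\Pri$ is
{\em admissible} if for all $i<j$
\begin{enumerate}
\item $q_j$ splits completely in $L_{q_i}$,
\item $(q_i/q_j)=-1$ if $j=i+k$, and $(q_i/q_j)=1$ otherwise.
\end{enumerate}
\end{Definition}

Condition (i) will make the $p$-Selmer group large, and condition (ii) will
keep the rank small. We postpone the proof of the next proposition to
Section~\ref{sec:large}.

\begin{Proposition}
\label{smallprimes}
There is a constant $C_1$ such that for every $k \ge 1$ there is an admissible
sequence $q_1,\ldots,q_{2k}$ with $\Nm q_i \le \exp(C_1k)$ for all $i$.
\end{Proposition}

\section{The Selmer classes}
\label{sec:selmer}

Let $q \in \Pri$, and fix a decomposition group $G_{K_q} \subset G_K$. It acts
trivially on $M$ and on $\mu_p$. Therefore
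\[ H^1(K_q,M) = H_q \otimes M, \qquad H_q = \Hom(G_{K_q},\F_p), \]
and $H_q$ has dimension $2$. After identifying $\mu_p$ with $\F_p$ we have
\begin{equation}
\label{tensor}
\langle \chi \otimes m, \chi' \otimes m' \rangle_q = [\chi,\chi']\, e(m,m'),
\end{equation}
where $[~,~]$ is the cup product on $H_q$ and $e$ is the Weil pairing. Both of
these forms are alternating and non-degenerate. We relax the Selmer group of
$E$ at $q$ by putting
\[ W_q = \{ \xi \in H^1(K,M) : \loc_v \xi \in \LL_v(E)
 \text{ for all } v \ne q \}. \]

\begin{Lemma}
\label{relaxed}
Let $q \in \Pri$. Then $\Lambda_q = \loc_q(W_q)$ is Lagrangian, and
$\Lambda_q = \chi_q \otimes M$ for some ramified character $\chi_q \in H_q$.
\end{Lemma}
\begin{Proof}
Let $I$ be the Lagrangian given by Theorem~\ref{duality}(ii) for
$T=S \cup \{q\}$, and let $\LL=\bigoplus_{v \in S}\LL_v(E)$. Then $\Lambda_q$
is the projection of $I \cap (\LL \oplus H^1(K_q,M))$ to the second summand.
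The orthogonal complement of this intersection is $I+(\LL \oplus 0)$. So
$y \in \Lambda_q^\perp$ if and only if $(0,y) \in I+(\LL \oplus 0)$, and this
holds if and only if $y \in \Lambda_q$. Thus $\Lambda_q$ is Lagrangian, and in
particular has dimension $2$.

Suppose that $\xi \in W_q$ is unramified at $q$. Its restriction to $G_F$ is a
homomorphism to $M$ unramified outside $S$, and so vanishes on $G_L$. Since
$G_{K_q} \subset G_L$ we get $\loc_q \xi = 0$.

Let $\chi_0,\chi_1$ be a basis for $H_q$ with $\chi_0$ unramified. We have just
seen that $\Lambda_q$ meets $\chi_0 \otimes M$ trivially. Hence
\[ \Lambda_q = \{ \chi_1 \otimes m + \chi_0 \otimes \phi(m) : m \in M \} \]
for some endomorphism $\phi$ of $M$. Pairing such an element with itself and
using~\eqref{tensor} gives $2[\chi_0,\chi_1]\, e(\phi(m),m)=0$. As $p$ is odd,
every non-zero $m$ is an eigenvector for $\phi$. So $\phi$ is a scalar, and we
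take $\chi_q=\chi_1+\phi\chi_0$.
\end{Proof}

\begin{Lemma}
\label{mutual}
Let $q,q' \in \Pri$ be distinct, and suppose that $q'$ splits completely in
$L_q$. Then $\loc_{q'}(W_q)=0$ and $\loc_q(W_{q'})=0$.
\end{Lemma}
\begin{Proof}
Every $\xi \in W_q$ restricts to a homomorphism on $G_F$ that vanishes on
$G_{L_q}$. This proves the first statement. Now let $\xi' \in W_{q'}$. In the
relation $\sum_v \langle \loc_v\xi,\loc_v\xi' \rangle_v=0$ the terms with
$v \ne q,q'$ vanish by Theorem~\ref{duality}(i), and the term with $v=q'$
vanishes by the first statement. Therefore
$\loc_q \xi' \in \Lambda_q^\perp=\Lambda_q$. But $\xi'$ is unramified at $q$,
so Lemma~\ref{relaxed} gives $\loc_q\xi'=0$.
\end{Proof}

If $E'$ is $p$-congruent to $E$ then we use a fixed congruence to identify
$E'[p]$ with $M$.

\begin{Lemma}
\label{tate}
Suppose that $E'$ is $p$-congruent to $E$ and has multiplicative reduction at
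$q \in \Pri$. Then the reduction is split, and $\LL_q(E')=H_q \otimes m$ for
some non-zero $m \in M$.
\end{Lemma}
\begin{Proof}
By the theory of the Tate curve, $E'[p]$ has a quotient of order $p$ on which
$G_{K_q}$ acts by a character with values $\pm 1$, and this character is
trivial exactly when the reduction is split. Since the action on $M$ is trivial
and $p$ is odd, the reduction is split. So there is a Tate parametrisation over
$K_q$. It maps $K_q^\times$ onto $E'(K_q)$, and $\mu_p$ onto a line
$\F_p m \subset M$. The point given by $u \in K_q^\times$ has Kummer cocycle
$\sigma \mapsto \sigma(u^{1/p})/u^{1/p} \in \mu_p$. Thus $\LL_q(E')$ is the
image of $H^1(K_q,\mu_p)$, which is $H_q \otimes m$.
\end{Proof}

The subspaces $\chi_q \otimes M$ and $H_q \otimes m$ meet in a line, whatever
the value of $m$. This is why we shall need no information about $E'$ at $q$
beyond its reduction type. We put $s=\sum_{v \in S}\dim H^1(K_v,M)$.

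\begin{Proposition}
\label{bigselmer}
Let $q_1,\ldots,q_{2k}$ be admissible. Suppose that $E'$ is $p$-congruent to
$E$, has multiplicative reduction at each $q_i$, and has at most $r$ other bad
primes outside $S$. Then
\[ \dim \Sel_p(E'/K) \ge 2k-s-2r. \]
\end{Proposition}
\begin{Proof}
By Lemmas~\ref{relaxed} and~\ref{tate} there exists $\xi_i \in W_{q_i}$ whose
localisation at $q_i$ is a non-zero element of $\LL_{q_i}(E')$. By
Lemma~\ref{mutual} we have $\loc_{q_j}\xi_i=0$ for all $j \ne i$. So the
$\xi_i$ span a space $V$ of dimension $2k$, and every element of $V$ satisfies
the local conditions for $E'$ at $q_1,\ldots,q_{2k}$.

At any other prime $v \notin S$ the elements of $V$ are unramified. If $E'$ has
good reduction at $v$ then they satisfy the local condition there. If not, the
local condition cuts out a subspace of $V$ of codimension at most $2$, by
Theorem~\ref{duality}(i) for $E$. Finally the conditions at the places in $S$
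cut out a subspace of codimension at most $s$.
\end{Proof}

\section{The choice of parameter}
\label{sec:param}

We need the number $r$ in Proposition~\ref{bigselmer} to be independent of
$k$. For this we use a sieve that is uniform in the residue classes removed.

\begin{Lemma}
\label{sieve}
There are constants $u$ and $Y_0$, depending only on $d$, with the following
property. Let $Y \ge Y_0$, and for each prime $\ell$ with
$2d<\ell \le Y^{1/u}$ let $\Omega_\ell$ be a set of at most $d$ residue classes
modulo $\ell$. Then more than $d$ of the integers $1 \le n \le Y$ lie in none
of these classes.
\end{Lemma}
\begin{Proof}
This is a sieve problem of dimension $d$, and the constant in the dimension
condition depends only on $d$. We apply the fundamental lemma
\cite[Lemma 6.3]{IK} with level $Y^{1/3}$. If $u$ is large in terms of $d$ then
the main term of the lower bound is at least
\[ \tfrac12 Y \prod_\ell \big(1-|\Omega_\ell|/\ell\big)
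 \gg_d Y(\log Y)^{-d}. \]
The remainder for a squarefree modulus $j$ is at most
$\prod_{\ell \mid j}|\Omega_\ell| \le j$ in absolute value. So the total error
is at most $Y^{2/3}$.
\end{Proof}

\begin{Proposition}
\label{param}
There are constants $k_0$ and $r$ such that for every $k \ge k_0$ there exist
an admissible sequence $q_1,\ldots,q_{2k}$ and $t \in \OO_K$, with
$g(t) \ne 0$, satisfying
\begin{enumerate}
\item $q_1,\ldots,q_k$ divide $g_1(t)$, and $q_{k+1},\ldots,q_{2k}$ divide
$g_2(t)$,
\item at most $r$ other primes outside $S$ divide $g(t)$,
\item $\log N(E_t) \ll k^2$.
\end{enumerate}
\end{Proposition}
\begin{Proof}
We take the sequence given by Proposition~\ref{smallprimes}. Let $Q$ be the
product of the distinct rational primes lying below the $q_i$. Then $Q$ is
coprime to $m_0$, tends to infinity with $k$, and satisfies $\log Q \ll k^2$.

Each $q_i$ splits completely in the splitting field of $g$, so both $g_1$ and
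$g_2$ have a root modulo $q_i$. If $v$ is any other prime of $K$ dividing $Q$
then its residue field has more than $\deg g$ elements, so $g$ takes a non-zero
value modulo $v$. By the Chinese remainder theorem there exists
$t_0 \in \OO_K$ such that every $t \equiv t_0 \pmod Q$ satisfies (i), and has
$g(t)$ a unit at the other primes dividing $Q$. We may assume that the
co-ordinates of $t_0$ with respect to a fixed integral basis lie between $0$
and $Q$.

Consider the polynomial $f(n)=N_{K/\Q}\, g(t_0+nQ)$ in the rational variable
$n$. It has degree $d$ and coefficients in $\Z[1/m_0]$. Its leading coefficient
is $Q^d$ times a unit of this ring. For $\ell \nmid m_0Q$ let $\Omega_\ell$ be
the set of roots of $f$ modulo $\ell$, and for the other primes let
$\Omega_\ell$ be empty. For $k$ sufficiently large, Lemma~\ref{sieve} with
$Y=Q$ gives an integer $1 \le n \le Q$ such that $f(n) \ne 0$ and every prime
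$\ell \nmid m_0Q$ dividing $f(n)$ exceeds $Q^{1/u}$. We put $t=t_0+nQ$.

All conjugates of $t$ are $O(Q^2)$. So $f(n)$ is a rational number of bounded
denominator and of size $O(Q^{2d})$. For large $k$ it is therefore divisible by
at most $(2d+1)u$ primes $\ell \nmid m_0Q$. Each prime counted in (ii) lies
above one of these, so we may take $r=(2d+1)u[K:\Q]$.

After a fixed rescaling the equation for $E_t$ has coefficients in $\OO_K$, and
its discriminant is a fixed polynomial in $t$. The conductor divides this
discriminant. Hence $\log N(E_t) \ll \log Q \ll k^2$.
\end{Proof}

\section{The Mordell-Weil rank}
\label{sec:rank}

We recall descent via $2$-isogeny from \cite[Section X.4]{Sil}. The curves
\[ A : y^2=x(x^2+ax+b), \qquad
 \widehat{A} : y^2=x\big(x^2-2ax+\widehat{b}\,\big),
 \qquad \widehat{b}=a^2-4b, \]
are $2$-isogenous. There is a homomorphism
$\alpha : A(K) \to K^\times/(K^\times)^2$ with $\alpha(x,y)=x$ for $x \ne 0$,
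and $\alpha(0,0)=b$. Writing $\widehat\alpha$ for the same map on
$\widehat{A}$ we have
\begin{equation}
\label{twodescent}
\rank A(K) \le \dim \im\alpha + \dim \im\widehat\alpha .
\end{equation}
If $a$ is integral and $b$ is a unit at a prime $v$, then the elements of
$\im\alpha$ have even valuation at $v$.

\begin{Lemma}
\label{square}
Let $v \nmid 2$ be a prime at which $a$ is integral and $b$ is a unit. Suppose
that $v$ divides $a^2-4b$ and that $A$ has split multiplicative reduction at
$v$. Then every element of $\im\alpha$ is a square in $K_v$.
\end{Lemma}
\begin{Proof}
The reduced curve is $y^2=x(x+a/2)^2$. Since the reduction is split, $-a/2$ is
a non-zero square modulo $v$. So is $b \equiv (a/2)^2$, and this deals with the
point $(0,0)$. Let $(x,y) \in A(K)$ with $x \ne 0$. If $x \equiv -a/2 \pmod v$
then $x$ is a square in $K_v$. Otherwise either $x$ has negative valuation, or
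$x^2+ax+b$ reduces to the non-zero square $(x+a/2)^2$. In both cases $x^2+ax+b$
is a non-zero square in $K_v$, and the equation for $A$ shows that $x$ is a
square too.
\end{Proof}

\begin{Proposition}
\label{smallrank}
Let $p=3$ and let $t$ be as in Proposition~\ref{param}. Then
\[ \rank E_t(K) \le 2(|S|+r). \]
\end{Proposition}
\begin{Proof}
We take $A=E_t$, so that
\[ a=2\cc_6(t), \qquad b=g_2(t)^3, \qquad \widehat{b}=-4\delta\, g_1(t)^3. \]
Let $T_1=\{q_1,\ldots,q_k\}$ and $T_2=\{q_{k+1},\ldots,q_{2k}\}$, and let $R$
be the set of primes in Proposition~\ref{param}(ii). No prime outside $S$
divides both $g_1(t)$ and $g_2(t)$. So $b$ is a unit outside
$T=S \cup R \cup T_2$, and $\im\alpha$ is contained in the group $K(T,2)$ of
square classes with even valuation outside $T$. The ring of $T$-integers is a
principal ideal domain, so by the unit theorem
\[ \dim K(T,2) = |T| \le |S|+r+k. \]
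By Lemmas~\ref{reduction} and~\ref{tate} the curve $A$ has split multiplicative
reduction at every $q_i$. Lemma~\ref{square} then shows that $\im\alpha$ lies
in the kernel of
\[ K(T,2) \longrightarrow \prod_{q \in T_1} K_q^\times/(K_q^\times)^2 . \]
Let $1 \le i,j \le k$. By Definition~\ref{admissible}(ii) and~\eqref{recip},
the element $\pi_{q_{k+j}} \in K(T,2)$ is a non-square at $q_i$ if and only if
$i=j$. So this map has rank at least $k$, and $\dim\im\alpha \le |S|+r$.

The isogenous curve $\widehat{A}$ also has split multiplicative reduction at
every $q_i$. Moreover $\widehat{b}$ is a unit outside $S \cup R \cup T_1$, and
the primes in $T_2$ divide $(-2a)^2-4\widehat{b}=16b$. The same argument with
$T_1$ and $T_2$ exchanged gives $\dim\im\widehat\alpha \le |S|+r$. We conclude
by~\eqref{twodescent}.
\end{Proof}

\begin{ProofOf}{Theorem~\ref{mainthm}}
Let $k' \ge k_0$. We apply Proposition~\ref{param} with $k'$ in place of $k$,
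and put $E'=E_t$. By Lemma~\ref{reduction} and Proposition~\ref{bigselmer} this
curve is $p$-congruent to $E$ and satisfies
\[ \dim\Sel_p(E'/K) \ge 2k'-s-2r. \]
If $p=3$ then Proposition~\ref{smallrank} bounds the rank, and~\eqref{kummer}
gives
\[ \dim\Sha(E'/K)[3] \ge 2k'-s-2r-2(|S|+r)-2 . \]
We take $k'$ to be $k$ plus a sufficiently large constant. Both lower bounds
are then at least $k$, and $\log N(E') \ll (k')^2 \ll k^2$.
\end{ProofOf}

\begin{Remark}
\label{five}
The argument of this section has no analogue for $p=5$. The fibre product of
$X(5)$ and $X_0(2)$ has genus $4$, so only finitely many curves $5$-congruent
to $E$ have a $K$-rational point of order $2$. Theorem~\ref{mainthm} does show
that either $\Sha[5]$ is unbounded among the curves $5$-congruent to $E$, or
infinitely many of them have rank $\gg \sqrt{\log N}$. Over $\Q$ the second
alternative would contradict the heuristic in \cite{PPVW}, but we cannot
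exclude it.
\end{Remark}

\section{The large sieve}
\label{sec:large}

It remains to prove Proposition~\ref{smallprimes}. The existence of admissible
sequences, with no bound on the norms, would follow from the Chebotarev density
theorem alone. To obtain the bound we use Linnik's method of applying a large
sieve inequality to a high power of a sum over primes; compare \cite{DK}.

We write $\Pri(X)=\{q \in \Pri : \Nm q \le X\}$. For each $w \in \Pri$ we fix a
prime $\widetilde{w}$ of $L$ above $w$, so that $\Nm\widetilde{w}=\Nm w$. For
$q \in \Pri$ let
\[ \Gamma_q = \Gal\big(L_q(\sqrt{\pi_q})/L\big)
 = \Gal(L_q/L) \times \{\pm 1\}. \]
The product decomposition holds since $[L_q:L]$ is odd, while
$L(\sqrt{\pi_q})/L$ is a quadratic extension ramified above $q$. By
Lemma~\ref{Lq} the order of $\Gamma_q$ is at most $h=2p^{[F:K]}$. If
$w \in \Pri$ and $w \ne q$ then $\widetilde{w}$ has a Frobenius element
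$\sigma_q(w) \in \Gamma_q$. Its second component is $(q/w)$. Since $L_q/K$ is
Galois, its first component is trivial if and only if $w$ splits completely
in~$L_q$.

\begin{Lemma}
\label{conductor}
There is an ideal $\fm$ of $L$, supported above $S$, with the following
property. For all $q \in \Pri$, every non-trivial character of $\Gamma_q$ has
conductor dividing $\fm q$, and is ramified at some prime above $q$.
\end{Lemma}
\begin{Proof}
The field $L$ is totally complex. The characters in question are unramified
outside $S \cup \{q\}$ and have order dividing $2p$. So they are tamely
ramified above $q$. Their conductors above $S$ are bounded, since the $2p$th
powers form an open subgroup of the multiplicative group of each completion.
The inertia groups above $q$ generate a subgroup of $\Gamma_q$ that maps onto
both factors, by Lemma~\ref{Lq}. As the factors have coprime orders, this
subgroup is $\Gamma_q$.
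\end{Proof}

We view the characters $\chi$ of $\Gamma_q$ as ray class characters of $L$
modulo $\fm q$, taking the value zero on ideals not coprime to $\fm q$. For a
finite set $U \subset \Pri$ we put
$\Sigma_U(\chi)=\sum_{w \in U}\chi(\widetilde{w})$.

We need a weak form of Landau's generalisation \cite{Landau} of the
P\'olya--Vinogradov inequality. Let $\eta=2/([L:\Q]+1)$. If $\chi$ is a
non-principal ray class character of $L$ modulo $\ff$, and $Y \ge 1$, then
\begin{equation}
\label{landau}
\sum_{\Nm\fa \le Y}\chi(\fa) \ll \Nm\ff \cdot Y^{1-\eta}.
\end{equation}
(The imprimitive case follows from the primitive case by M\"obius inversion.)

\begin{Lemma}
\label{equi}
There is a constant $0<\eps \le 1/3$ such that the following holds for all
sufficiently large $X$. Let $U \subset \Pri(X)$ with $|U| \ge X^{1-\eps}$.
Then, with at most $X^{1/2}$ exceptions, every $q \in \Pri(X)$ satisfies
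\begin{equation}
\label{count}
\#\{ w \in U : w \ne q, \ \sigma_q(w)=\sigma \} \ge \frac{|U|}{2h}
\quad \text{ for all } \sigma \in \Gamma_q .
\end{equation}
\end{Lemma}
\begin{Proof}
Let $B$ be the set of $q \in \Pri(X)$ for which some non-trivial character
$\psi_q$ of $\Gamma_q$ satisfies $|\Sigma_U(\psi_q)|>|U|/(4h)$. If
$q \notin B$ then, by orthogonality of characters, the left hand side
of~\eqref{count} is at least
\[ \frac{1}{|\Gamma_q|}\Big(|U|-1-\frac{|U|}{4}\Big) \ge \frac{|U|}{2h}, \]
provided that $|U| \ge 4$. So it is enough to show that $|B| \le X^{1/2}$.

We fix an integer $\nu$ with $\nu\eta \ge 2[L:K]+1$, and put $Y=X^\nu$. For
$q \in B$ let $z_q$ be the complex vector $(\psi_q(\fa))$, indexed by the
integral ideals $\fa$ of $L$ of norm at most $Y$. We estimate the Hermitian
Gram matrix of these vectors. The diagonal entries are $O(Y)$. If $q \ne q'$
then Lemma~\ref{conductor} shows that $\psi_q\overline{\psi}_{q'}$ is a
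non-principal character modulo $\fm qq'$. So by~\eqref{landau} the other
entries are
\[ O\big(X^{2[L:K]}\,Y^{1-\eta}\big) = O(Y/X). \]
Since $|B| \ll X$, the absolute values in each row have sum $O(Y)$. The largest
eigenvalue of the Gram matrix is therefore $O(Y)$. It follows that, for any
complex numbers $c_\fa$,
\begin{equation}
\label{large}
\sum_{q \in B}\Big|\sum_{\Nm\fa \le Y}c_\fa\psi_q(\fa)\Big|^2
 \ll Y \sum_{\Nm\fa \le Y}|c_\fa|^2 .
\end{equation}

We take $c_\fa$ to be the number of $(w_1,\ldots,w_\nu) \in U^\nu$ with
$\widetilde{w}_1\cdots\widetilde{w}_\nu=\fa$. The inner sum on the left
of~\eqref{large} is then $\Sigma_U(\psi_q)^\nu$. Moreover $c_\fa \le \nu!$ and
$\sum c_\fa=|U|^\nu$. Hence
\[ |B| \Big(\frac{|U|}{4h}\Big)^{2\nu} \ll X^\nu |U|^\nu , \]
and so $|B| \ll (X/|U|)^\nu \le X^{\nu\eps}$. The lemma follows with
$\eps=1/(3\nu)$.
\end{Proof}

\begin{ProofOf}{Proposition~\ref{smallprimes}}
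By the Chebotarev density theorem for the fixed extension $L/K$, we have
$|\Pri(X)| \gg X/\log X$ for large $X$. We may therefore choose $C_1$ so that,
for every $k \ge 1$, the number $X=\exp(C_1k)$ is large enough for
Lemma~\ref{equi} and satisfies
\begin{equation}
\label{sizes}
(2h)^{-2k}\,|\Pri(X)| \ge X^{1-\eps} > 2kX^{1/2}.
\end{equation}

We choose the primes one at a time. Suppose that $q_1,\ldots,q_{i-1}$ have been
chosen. For $i \le j \le 2k$ let $U_j$ be the set of primes in $\Pri(X)$,
distinct from those chosen, that satisfy the conditions imposed on $q_j$ by
$q_1,\ldots,q_{i-1}$ in Definition~\ref{admissible}. We assume inductively that
\[ |U_j| \ge (2h)^{1-i}\,|\Pri(X)| \quad \text{ for all } j \ge i. \]
This is clear when $i=1$. By~\eqref{sizes} we may apply Lemma~\ref{equi} to
each $U_j$ with $j>i$, and the total number of exceptional primes is less than
$|U_i|$. We choose $q_i \in U_i$ that is exceptional for none of these sets.
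The conditions that $q_i$ imposes on $q_j$ amount to prescribing the element
$\sigma_{q_i}(q_j)$ of $\Gamma_{q_i}$. By~\eqref{count} they are met by at
least $|U_j|/(2h)$ primes in $U_j \setminus \{q_i\}$. This completes the
induction.
\end{ProofOf}

\section{An example}
\label{sec:example}

We write out the family used for Corollary~\ref{corQ}(i). The curve
$E : y^2+y=x^3-x$ has conductor $37$ and invariants $c_4=48$, $c_6=-216$.
Putting $t=12z$ in the formulae of Section~\ref{sec:fam} gives
\[ \D(t)=2^8 3^3 f_0(z), \qquad \cc_4(t)=12^4 f_4(z), \qquad
 \cc_6(t)=12^6 f_6(z), \]
where
\begin{align*}
f_0(z) &= 3z^4-6z^2+3z-1, \\
f_4(z) &= 48z^4-72z^3+96z^2-24z-7, \\
f_6(z) &= -216z^6+1152z^5-1080z^4+540z^3-360z^2+276z-45 .
\end{align*}
These satisfy $f_4^3-f_6^2=2^6 \cdot 37\, f_0^3$, and $f_0$ is the $3$-division
polynomial of $E$. After rescaling, the family in Definition~\ref{defEt}
becomes
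\[ y^2 = x\big(x^2+2f_6(z)x+f_4(z)^3\big). \]
For instance $z=0$ gives $y^2=x(x^2-90x-343)$. Every non-singular member with
$z \in \Q$ has the same mod $3$ representation as $E$, with image
$\operatorname{GL}_2(\F_3)$, and so has no rational $3$-isogeny. By the proof
of Theorem~\ref{mainthm}, for every $k$ there is a member with $12z \in \Z$ and
$|z| \le \exp(O(k^2))$ whose Tate-Shafarevich group contains $(\Z/3\Z)^k$.

\end{document}
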